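\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{ex}{Example}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Hi}{\mathcal H}
\newcommand{\N}{\mathcal N}
\newcommand{\Sm}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\CD}{\operatorname{CD}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\curv}{\operatorname{curv}}

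\title{Torsion-free hyperbolic groups of conformal dimension less than two are virtually Kleinian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $G$ be a torsion-free Gromov-hyperbolic group whose boundary has Ahlfors regular conformal dimension less than $2$. We prove that a subgroup of finite index of $G$ acts convex cocompactly on some real hyperbolic space $\HH^n$. No assumption is made on the topology of the boundary. The action is first built on the infinite dimensional hyperbolic space, by deforming along an $\ell^2$-cocycle, and is then moved to finite dimension by means of random orthogonal matrices.
\end{abstract}
\tableofcontents

\section{Introduction}
The \emph{Ahlfors regular conformal dimension} $\CD(Z)$ of a metric space $Z$ is the infimum of the numbers $Q$ for which $Z$ is quasisymmetric to an Ahlfors $Q$-regular space. The visual metrics on the boundary of a hyperbolic group $G$ are all quasisymmetric, so $\CD(\partial G)$ depends only on $G$. Cavallucci \cite{Cav22} showed that $\CD$ is upper semicontinuous along Gromov-Hausdorff convergent sequences of uniformly perfect, uniformly quasi-selfsimilar spaces. He also showed that it is continuous along suitable convergent sequences of quasiconvex-cocompact actions, because the acting groups are eventually isomorphic. Here we ask the converse question: what does the value of $\CD(\partial G)$ say about $G$? The strongest kind of answer is a uniformization.

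\begin{defin}
A hyperbolic group is \emph{virtually Kleinian} if a subgroup of finite index is isomorphic to a discrete, convex cocompact group of isometries of the real hyperbolic space $\HH^n$, for some finite $n$.
\end{defin}

The classical uniformization theorems concern subsets of the $2$-sphere and give $n=3$. Bonk and Kleiner \cite{BK05} treated $2$-sphere boundaries which attain their conformal dimension, and a proof of Cannon's conjecture in general is given in \cite{OAI26a}. Ha\"issinsky \cite{Hai15} proved that $G$ is virtually Kleinian if $\partial G$ is \emph{planar} and $\CD(\partial G)<2$. For non-planar boundaries there are constructions for special families, such as the polygons of finite groups of \cite{Kap05}. Cubulated hyperbolic groups have Anosov representations \cite{DFWZ}, but the targets have higher rank. Our main result removes planarity from Ha\"issinsky's theorem, at the price of raising the dimension.

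\begin{theorem}\label{thm-main}
Let $G$ be a hyperbolic group with $\CD(\partial G)<2$. Then $G$ is virtually Kleinian if and only if it is virtually torsion-free.
\end{theorem}

Thus $\partial G$ is quasisymmetric to a subset of a round sphere on which a subgroup of finite index acts by M\"obius transformations. By the semicontinuity theorem of \cite{Cav22}, the conclusion also holds for all but finitely many terms of any sequence of torsion-free hyperbolic groups whose boundaries converge, in the setting of that theorem, to a space of conformal dimension less than $2$.

\begin{ex}
The boundary of the right-angled Fuchsian building $I_{p,q}$, with $p\ge5$ and $q\ge3$, is a Menger curve of conformal dimension $1+\log(q-1)/\operatorname{arccosh}\frac{p-2}{2}$, see \cite{Bou97}. This is less than $2$ when $p\ge q+2$. So one cannot take $n=3$ in Theorem \ref{thm-main}. The theorem also applies to the torsion-free groups of conformal dimension $1$ described in \cite{CM22}, among them the one-ended hyperbolic graphs of free groups with cyclic edge groups.
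\end{ex}

The core of the paper is the following case. For hyperbolic groups, being virtually (compact) special is the same as being cubulated.

\begin{theorem}\label{thm-special}
A virtually special hyperbolic group $G$ with $\CD(\partial G)<2$ is virtually Kleinian.
\end{theorem}

We start from the action of $G$ on the infinite dimensional hyperbolic space which fixes a point and is a multiple of the regular representation on the tangent space. The hypothesis gives an $\ell^2$-cocycle along which geodesics move diffusively, and it makes the deformation in this direction unobstructed. Negative curvature turns diffusion into linear escape, so the deformed action is convex cocompact. To reach finite dimension we need orthogonal representations whose \emph{exterior squares} have a uniform spectral gap in degree two. We get them from a free quotient of a finite index subgroup, for which the gap survives every orthogonal twist. This quotient is built in Section \ref{sec-gap}, and Theorem \ref{thm-special} is proved in Section \ref{sec-def}. Sections \ref{sec-sub} and \ref{sec-tf} contain group-theoretic input, proved in full for lack of a published reference. The last one is needed only to deduce Theorem \ref{thm-main} from Theorem \ref{thm-special}.

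Several ideas come from earlier work. Functions of finite energy are used as in \cite{BP03}. The model for the deformation is the embedding of trees in \cite{BIM05}. Correcting almost representations by the vanishing of $H^2$ is a standard device, see \cite{DGLT20}. Spectral gaps are transferred to finite dimension by strong convergence, as in \cite{HM23}. Proposition \ref{prop-qc} is an analogue of the Ahlfors finiteness theorem and of \cite{BJ97}. The ordinal induction in Section \ref{sec-tf} is that of Hughes and Dubrovin, see \cite{DHS04,Gra20}.

The proof does not bound $n$, the index, or the Hausdorff dimension of the limit set. Some hypothesis on $G$ is necessary, since infinite groups with property (T) and the non-residually finite group of \cite{OAI26b} are not virtually Kleinian. We do not know whether $2$ is the best threshold.

\begin{question}
What is the infimum of $\CD(\partial G)$ over the torsion-free hyperbolic groups which are not virtually Kleinian? In Theorem \ref{thm-main}, can the limit set be chosen of Hausdorff dimension less than $2$?
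\end{question}

\section{Preliminaries}
Both theorems are classical for virtually free groups, and are unaffected by passing to a subgroup of finite index. So \emph{from now on $G$ is a torsion-free, non-elementary hyperbolic group with $\CD(\partial G)<2$}. Then $\partial G$ has topological dimension at most $1$, hence $\operatorname{cd}G\le2$ by \cite{BM91}.

\subsection{Hyperbolic and special groups}
Let $G$ act freely and cocompactly on a connected, locally finite complex $X$. Distances $d$ are measured in the $1$-skeleton. Fix a vertex $o$ and write $|x|=d(o,x)$. For small $a>0$, giving the length $e^{-a|e|}$ to each edge $e$ defines a metric $\rho=\rho_o$. It makes $\bar X=X^{(0)}\cup\partial G$ compact, and $\rho(x,y)\asymp e^{-a(x|y)_o}$ for distinct $x,y\in\bar X$, see \cite[Chapter 4]{BHK01}.

We write $\Lambda(H)$ for the limit set of a subgroup. If $H,H'$ are quasiconvex then so is $H\cap H'$, and $\Lambda(H\cap H')=\Lambda(H)\cap\Lambda(H')$. An infinite quasiconvex subgroup has finite index in the stabilizer of its limit set. It also has \emph{finite height}: the number of its conjugates containing a common infinite subgroup is bounded \cite{GMRS98}.

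\begin{theo}\label{theo-cited}
Let $B$ be a hyperbolic group.
\begin{itemize}
\item[(i)] \textup{\cite{HW08}} If $B$ is virtually special then it is residually finite, and its quasiconvex subgroups are separable and virtually special.
\item[(ii)] \textup{\cite[Theorems A and D]{GM23}} If $B$ acts cocompactly on a $\mathrm{CAT}(0)$ cube complex with quasiconvex hyperplane stabilizers, then the vertex stabilizers are quasiconvex. If they are all virtually special then so is $B$.
\item[(iii)] \textup{\cite{KL24}} If $B$ is virtually special, $\operatorname{cd}B\le2$ and $b_2^{(2)}(B)=0$, then $B$ is virtually free-by-cyclic. The free kernel may have infinite rank.
\item[(iv)] \textup{\cite{BS78}} If $\varphi\colon B\to\Z$ is onto then $B$ is an HNN extension whose vertex and edge groups are finitely generated subgroups of $\ker\varphi$.
\end{itemize}
\end{theo}

\subsection{Functions of finite energy}
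Let $\A$ be the algebra of continuous functions $f\colon\bar X\to\R$ whose differential $df$ is square summable on the edges. The \emph{energy} of $f$ is $\|df\|_2^2$. The next lemma is essentially in \cite{BP03}.

\begin{lemma}\label{lemma-energy}
The algebra $\A$ is dense in $C(\bar X)$. Two disjoint closed subsets of $\bar X$ have neighbourhoods on which some $f\in\A$ equals $0$ and $1$ respectively. Every open cover of $\bar X$ has a finite subordinate partition of unity in $\A$.
\end{lemma}
\begin{proof}
Let $d'$ be an Ahlfors $Q$-regular metric on $\partial G$, quasisymmetric to $\rho$, with $Q<2$. For each vertex $x$ choose $\hat x\in\partial G$ with $\rho(x,\hat x)\le Ce^{-a|x|}$. Let $B_x\subseteq\partial G$ be the $\rho$-ball of center $\hat x$ and radius $C'e^{-a|x|}$, with $C'$ so large that $\hat y\in B_x$ for all neighbours $y$ of $x$. Let $r_x$ be its $d'$-diameter.

The balls with $|x|=n$ have bounded overlap, and by quasisymmetry each contains a $d'$-ball of radius comparable to $r_x$. Hence $\sum_{|x|=n}r_x^Q$ is bounded in $n$. Quasisymmetric maps of uniformly perfect spaces are H\"older, so $r_x$ decays exponentially with $|x|$. Therefore $\sum_xr_x^2<\infty$. It follows that $x\mapsto u(\hat x)$ belongs to $\A$ for every $d'$-Lipschitz function $u$.

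Finitely supported functions belong to $\A$ too, so $\A$ is dense by the Stone-Weierstrass theorem. The other claims follow because $\A$ is stable under composition with Lipschitz functions.
\end{proof}

\section{Finitely generated subgroups}\label{sec-sub}

\begin{prop}\label{prop-qc}
Every finitely generated subgroup $H$ of $G$ is quasiconvex.
\end{prop}
\begin{proof}
Let $X$ be a simplicial Cayley graph with edge set $E$, and extend functions affinely over edges. Let $Y$ be a connected $H$-invariant subgraph with finitely many orbits of edges. Inside the space of square summable differentials, let $V$ be the orthogonal complement of those vanishing on $Y$. Let $P$ be the projection of $\ell^2(E)$ onto $V$. Restriction to $Y$ is injective on $V$, so the von Neumann dimension of $V$ is finite:
$$\sum_{e\in H\backslash E}\|P1_e\|^2=\dim_HV\le\#\big(H\backslash E(Y)\big).$$
It is therefore enough to find $R,c>0$, depending only on $X$, with this property: if a vertex $z$ lies on a geodesic joining distinct vertices $y,y'$ of $Y$, then $\|P1_e\|\ge c$ for some edge $e$ within distance $R$ of $z$. Indeed such vertices $z$ then form finitely many $H$-orbits.

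After a translation we can assume $z=o$. Then $\rho(y,y')\ge3\rho_0$, where $\rho_0>0$ depends only on $X$. By Lemma \ref{lemma-energy} and compactness there are $f_1,\dots,f_m\in\A$ such that $\max_i|f_i(x)-f_i(x')|\ge1$ for all points $x,x'$ of the graph with $\rho(x,x')\ge\rho_0$. Write $Pdf_i=dg_i$. The function $f_i-g_i$ is constant on $Y$.

Suppose that $\|dg_i\|\le\eps$ for all $i$. Put $w_e=e^{-a|e|}$ and define $\beta$ by $\beta\sum_{n\ge0}e^{-an/2}=1/4$. Call $e$ \emph{heavy} if $|dg_i(e)|>\beta w_e^{1/2}$ for some $i$. The sum of $w_e$ over the heavy edges is at most $m\eps^2/\beta^2$. The points joined to $o$ by a geodesic through $e$ form a set of $\rho$-diameter at most $Cw_e$. Let $S$ be the union of these sets over the heavy edges. Outside $S$ we have $|g_i-g_i(o)|\le1/4$ for all $i$.

Fix $\eps$ with $Cm\eps^2/\beta^2<\rho_0$. The function $\rho(y,\cdot)$ maps $S$ to a set of measure less than $\rho_0$. It maps a path from $y$ to $y'$ in $Y$ onto a set containing $[0,3\rho_0]$. So there are $x,x'\in Y\setminus S$ with $\rho(x,x')\ge\rho_0$. But then $|f_i(x)-f_i(x')|=|g_i(x)-g_i(x')|\le1/2$ for all $i$, a contradiction.

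Hence $\|Pdf_i\|>\eps$ for some $i$. Each $df_i$ is within $\eps/2$ of its restriction to a fixed finite set of edges, so one of these edges satisfies $\|P1_e\|\ge c$.
\end{proof}

\begin{prop}\label{prop-b2}
Every non-trivial finitely generated subgroup $H$ of $G$ has $b_2^{(2)}(H)=0$ and surjects onto $\Z$.
\end{prop}
\begin{proof}
By Proposition \ref{prop-qc} the group $H$ is hyperbolic. Let $X$ be a contractible Rips complex of $H$. Lemma \ref{lemma-energy} holds for $X$, by restricting functions from $G$.

We claim that every finitely supported $2$-cocycle $\alpha$ is the coboundary of an $\ell^2$-cochain. Write $\alpha=\delta\omega_0$, and let $u(x,y)$ be the sum of $\omega_0$ along a geodesic from $x$ to $y$. Geodesic triangles bound discs in a bounded neighbourhood of their sides. So there is $\eps>0$ such that $u(x,y)+u(y,z)=u(x,z)$ whenever $x,y,z$ are pairwise $\eps$-close for $\rho$. Take a partition of unity $\{\psi_i\}\subseteq\A$ with supports of diameter less than $\eps/3$, and a vertex $x_i$ in each support. Put $f(x)=\sum_i\psi_i(x)u(x_i,x)$. For all but finitely many edges $(x,y)$, choosing $j$ with $\psi_j(x)\ne0$, we get
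$$df(x,y)=\omega_0(x,y)+\sum_id\psi_i(x,y)\,u(x_i,x_j).$$
So $\omega_0-df$ is square summable, and the claim follows.

Consequently an $\ell^2$-cycle $\sigma$ of degree $2$ pairs trivially with every finitely supported cocycle. Since $\operatorname{cd}H\le2$, the module $M=C_2(X)/\partial C_3(X)$ is finitely generated and projective. The image of $\sigma$ in $\ell^2(H)\otimes_{\R H}M$ is killed by all homomorphisms $M\to\R H$, so it is zero. Thus $\sigma$ is a boundary and $b_2^{(2)}(H)=0$. Finally $1-b_1(H)\le\chi(H)=-b_1^{(2)}(H)\le0$.
\end{proof}

\begin{cor}\label{cor-graph}
If $G$ is virtually special then a subgroup $\Gamma$ of finite index is the fundamental group of a finite graph of finitely generated, quasiconvex, free groups.
\end{cor}
\begin{proof}
Combine the two propositions with Theorem \ref{theo-cited}(iii) and (iv).
\end{proof}

\section{A free quotient with a spectral gap}\label{sec-gap}
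In this section and the next, $G$ is virtually special and $\Gamma$ is as in Corollary \ref{cor-graph}. Let $T$ be its Bass-Serre tree. Realize the vertex and edge groups by finite graphs, and join each edge graph to the adjacent vertex graphs by two mapping cylinders. Let $X$ be the universal cover of this finite $2$-complex.

Let $\Delta\le\Gamma$ have finite index and let $V$ be an orthogonal representation of $\Delta$. We denote by $C^k(\Delta,V)$ the $\Delta$-equivariant $k$-cochains of $X$ with values in $V$. We give it the $\ell^2$-norm over the cells of $\Delta\backslash X$.

\begin{prop}\label{prop-gap}
After replacing $\Gamma$ by a subgroup of finite index, there are $\kappa>0$ and a homomorphism $q$ of $\Gamma$ onto a free group $F$ with the following property. If $V$ is any orthogonal representation of $\Gamma$ and $W$ is a subrepresentation of $\ell^2(F)\otimes V$, then $\delta\colon C^1(\Gamma,W)\to C^2(\Gamma,W)$ has a right inverse of norm at most $\kappa$.
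\end{prop}

We need some notation. The complex $X$ contains a tree $X_v$ for each vertex $v$ of $T$. It also contains a tree $X_e$ for each edge $e$, which we call a \emph{wall}. A wall separates $X$. If $e$ is oriented, $Z(e)$ denotes the closed side of $X_e$ into which $e$ points. Walls are uniformly quasiconvex, hence so are the half-spaces $Z(e)$. In particular a half-space far from the base point has small $\rho$-diameter.

Each $2$-cell $c$ has exactly one edge in a wall. Let $\tau(c)$ be the corresponding edge of $T$, oriented away from $c$, and put $Z(c)=Z(\tau(c))$.

For finitely supported real $2$-cochains, $\alpha\sim\alpha'$ means that $\alpha-\alpha'$ is the coboundary of a finitely supported cochain. Let $h$ be a locally constant function on the closure $\bar X_e\subseteq\bar X$, so that $dh$ is finitely supported. Extend $h$ arbitrarily to the vertices of $Z(e)$ and put
$$[e,h]=\delta(1_{Z(e)}\,dh).$$
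This cochain does not depend on the extension. It is a finite combination of the cochains $1_c$ with $\tau(c)=e$. The wall edge of such a cell $c$ cuts $X_e$ into two halves with disjoint closures. If $h$ is the indicator function of either half, then $[e,h]=\pm1_c$.

\begin{lemma}\label{lemma-push}
There is $M$ with the following property. For every $2$-cell $y$ and every vertex $o$ with $d(o,y)\ge M$ we have $1_y\sim\sum_{i}b_i1_{c_i}$, with at most $M$ terms, where $|b_i|\le M$, $d(y,c_i)\le M$, and every geodesic from $o$ to $Z(c_i)$ passes within distance $M$ of $y$.
\end{lemma}
\begin{proof}
There are finitely many orbits of cells, so we fix $y$ and base the metric $\rho$ at $y$. Fix $\zeta\in\partial\Gamma$. Write $1_y=\pm[e,h]$, choosing the half so that $h$ vanishes on $U\cap\bar X_e$ for some closed neighbourhood $U$ of $\zeta$ in $\bar X$.

Let $v$ be the terminal vertex of $e$, and let $Y_v$ be the union of the mapping cylinders at $v$ with $X_v$. The stabilizer of $v$ is free and quasiconvex, so $\bar Y_v$ is totally disconnected. Hence $h$ extends to a locally constant function $g\colon\bar Y_v\to\{0,1\}$ which vanishes on $U\cap\bar Y_v$. Its differential is finitely supported. Extend $g$ to $Z(e)$, and let $e'$ range over the other edges at $v$, oriented away from $v$. The cochain $1_{Z(e)}dg-\sum_{e'}1_{Z(e')}dg$ is finitely supported, so
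$$[e,h]\sim\sum_{e'}[e',g|_{\bar X_{e'}}].$$
Only finitely many terms are non-zero.

Repeat this $k$ times. We get $1_y\sim\sum\pm[e',h']$, where the edges $e'$ point away from $e$ and lie $k$ steps beyond it. Each $h'$ is non-constant and vanishes on $U$, so $X_{e'}\not\subseteq U$. For large $k$ the half-spaces $Z(e')$ are so small that they stay at positive $\rho$-distance from a smaller neighbourhood $U'$ of $\zeta$. Then the Gromov products $(o|x)_y$ are bounded for $o\in U'$ and $x\in Z(e')$. Finitely many sets $U'$ cover all the vertices far from $y$.
\end{proof}

\begin{lemma}\label{lemma-step}
For every $2$-cell $c$ there is a finite relation $1_c\sim\sum_ja_j1_{c_j}$ such that:
\begin{itemize}
\item[(i)] each $Z(c_j)$ is contained in $Z(c)$ and is disjoint from its wall;
\item[(ii)] the indices can be partitioned into classes $J$ so that, within a class, the half-spaces $Z(c_j)$ are pairwise disjoint, and $\sum_J\big(\sum_{j\in J}a_j^2\big)^{1/2}\le1/2$.
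\end{itemize}
\end{lemma}
\begin{proof}
Let $e=\tau(c)$ and let $o$ be a vertex of $c$. Lemma \ref{lemma-energy} gives $f\in\A$ equal to $0$ and $1$ near the closures of the two halves of $X_e$. Then $1_c=\pm\delta(1_{Z(e)}df)$. Truncating $1_{Z(e)}df$ to the ball $B(o,L)$ gives $1_c\sim\sum_ya_y1_y$, where the cells $y$ meet the sphere of radius $L$. The sum $\sum a_y^2$ is bounded by a constant times the energy of $f$ near this sphere. So it tends to $0$ as $L\to\infty$. Since $f$ is locally constant near $\bar X_e$, for large $L$ the cells with $a_y\ne0$ lie in $Z(e)$ and their $\rho$-distance from $X_e$ is bounded below.

Apply Lemma \ref{lemma-push} to each such $y$, and let $\sum a_j1_{c_j}$ be the resulting sum. Each $Z(c_j)$ is joined to its cell $y$ by a path of bounded length, and together they form a connected set whose $\rho$-diameter tends to $0$. This gives (i) for large $L$.

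If half-spaces coming from $y$ and $y'$ meet, then one geodesic from $o$ passes near both $y$ and $y'$, so $d(y,y')$ is bounded. Hence each $Z(c_j)$ meets boundedly many others, and the number of classes needed in (ii) is bounded independently of $L$. As $\sum a_j^2\le M^3\sum a_y^2\to0$, we get (ii) for large $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-gap}]
Choose the relations of Lemma \ref{lemma-step} equivariantly. Let $T_c$ be the finite subtree of $T$ spanned by $\tau(c)$ and the edges $\tau(c_j)$. Edge stabilizers are separable. So we can replace $\Gamma$ by a normal subgroup of finite index in which no element maps an edge of $T_c$ to a different edge of $T_c$, for any $c$. Let $N_0$ be the normal subgroup generated by the vertex stabilizers. The group $F=\Gamma/N_0$ acts freely and cocompactly on the tree $T'=N_0\backslash T$, so it is free. The projection $T\to T'$ is locally injective, hence injective, on each $T_c$.

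Iterating the relations $k$ times gives $1_c\sim\sum_{c'}a^k_{cc'}1_{c'}$. For an oriented edge $e$ of $T'$, let $\mu^k_c(e)$ be the sum of $|a^k_{cc'}|$ over the cells $c'$ such that $\tau(c')$ projects to $e$. By (i) and induction, $\mu^k_c$ is supported on edges which end in the half-tree of $T'$ into which the image of $\tau(c)$ points. These edges lie within distance $Ck$ of that image.

We have $\mu_c^{k+1}\le\sum_j|a_j|\mu^k_{c_j}$. For indices in the same class the half-trees are disjoint in $T'$, because $T_c$ embeds. So (ii) gives
$$\|\mu^k_c\|_2\le2^{-k}.$$

For $\alpha\in C^2(\Gamma,\ell^2(F)\otimes V)$ put $(A_k\alpha)(c')=\sum_ca^k_{cc'}\alpha(c)$. The operator $A_k$ is given by a matrix of fixed size over $\R\Gamma$, and the relations say that $1-A_k=\delta P_k$ for another such matrix $P_k$. Writing $\lambda$ for the regular representation of $F$ and $\sigma$ for the representation on $V$, we have
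$$\Big\|\sum_gu_g\,\lambda(q(g))\otimes\sigma(g)\Big\|\le\Big\|\sum_g|u_g|\,\lambda(q(g))\Big\|\qquad\text{for all }\textstyle\sum u_gg\in\R\Gamma.$$
For an entry of $A_k$, the element $\sum|u_g|q(g)$ of $\R F$ has $\ell^2$-norm at most $2^{-k}$. It is supported in a ball of radius $O(k)$. Haagerup's inequality \cite{Haa79} gives $\|A_k\|\le Ck^{3/2}2^{-k}$, with $C$ independent of $V$.

Fix $k$ with $\|A_k\|\le1/2$ for all $V$. Then $P_k(1-A_k)^{-1}$ is a right inverse of $\delta$. Its norm is bounded independently of $V$, and it preserves subrepresentations.
\end{proof}

\section{Deformations into real hyperbolic spaces}\label{sec-def}
We keep the notation of Proposition \ref{prop-gap}, including $N_0=\ker q$. Let $\Hi$ be a real Hilbert space. Give $\R\oplus\Hi$ the form $-t^2+|\xi|^2$, and let $\HH(\Hi)$ be the associated hyperbolic space, with base point $p=(1,0)$. Let $\g(\Hi)$ be the Lie algebra of the Hilbert-Schmidt operators which are skew for this form, with the Hilbert-Schmidt norm. As a representation of $O(\Hi)$ it is $\Hi\oplus\Lambda^2\Hi$. A vector $\beta\in\Hi$ corresponds to the \emph{boost} $(t,\xi)\mapsto(\langle\beta,\xi\rangle,t\beta)$.

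Let $\Delta\le\Gamma$ have finite index and let $\pi\colon\Delta\to O(\Hi)$ be a representation. A \emph{connection} is an element $A\in C^1(\Delta,\g(\Hi))$. For an edge path $\gamma=e_1\cdots e_k$ we put
$$\hol(\gamma)=\exp A(e_1)\cdots\exp A(e_k),\qquad D_A(\gamma)=d(p,\hol(\gamma)p).$$
Choose base vertices for the $2$-cells equivariantly. If $\|A\|_\infty$ is small then $\curv(A)(c)=\log\hol(\partial c)$ defines an element of $C^2(\Delta,\g(\Hi))$, and $A$ is \emph{flat} if it vanishes.

For a flat connection, $\hol(\gamma)$ depends only on the endpoints of $\gamma$. The formula $\theta(g)=\hol(o,go)\pi(g)$ then defines an isometric action of $\Delta$ on $\HH(\Hi)$. The map $\Phi(x)=\hol(o,x)p$ is $\theta$-equivariant, and $d(\Phi(x),\Phi(y))=D_A(\gamma)$ for any path $\gamma$ from $x$ to $y$.

\begin{lemma}\label{lemma-correct}
There is $\eps_0\in(0,1/4)$, depending only on $X$ and $\kappa$, with the following property. Suppose that $\delta\colon C^1(\Delta,\g(\Hi))\to C^2(\Delta,\g(\Hi))$ has a right inverse $S$ of norm at most $2\kappa$. If $\|A\|_\infty\le\eps_0$ and $4\kappa\|\curv(A)\|\le\eps_0$, then there is a flat connection $A'$ with $\|A'-A\|\le4\kappa\|\curv(A)\|$.
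\end{lemma}
\begin{proof}
The Hilbert-Schmidt operators form a Banach algebra, and $X$ has bounded geometry. So the derivative of $\curv$ at $A$ differs from $\delta$ by an operator of norm at most $C\|A\|_\infty$. The constant $C$ does not depend on $\Delta$, $\Hi$ or $\pi$. If $8\kappa C\eps_0\le1$, the map $\alpha\mapsto\alpha-\curv(A+S\alpha)$ is a $\frac12$-contraction of the ball $\|\alpha\|\le2\|\curv(A)\|$ into itself. Take $A'=A+S\alpha$, where $\alpha$ is the fixed point.
\end{proof}

Let $E$ be the set of edges of $X$, oriented equivariantly. Let $\Pi$ be the orthogonal projection of $\ell^2(E)$ onto the square summable cocycles, and put $b(e)=\Pi1_e$. Boundaries of cells are orthogonal to cocycles, so $b\in C^1(\Gamma,\ell^2(E))$ satisfies $\delta b=0$.

\begin{lemma}\label{lemma-riesz}
There is $c_0\in(0,1)$ such that, for every geodesic $e_1\cdots e_k$ in $X$ and all real numbers $a_j$,
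$$c_0\sum a_j^2\le\Big|\sum a_jb(e_j)\Big|^2\le\sum a_j^2.$$
\end{lemma}
\begin{proof}
The upper bound holds because $\Pi$ is a projection. Let $x_0,\dots,x_k$ be the vertices of the geodesic. For any vertex $x$, let $n(x)$ be the index of a closest one. For a constant $L$ put
$$U_i^-=\{n\le i-L\}\cup\{x_0,\dots,x_{i-1}\},\qquad U_i^+=\{n\ge i+L\}\cup\{x_i,\dots,x_k\}.$$
By hyperbolicity we can fix $L$, depending only on $X$, so that $n$ changes by at most $L$ along an edge and all geodesics from $U_i^-$ to $U_i^+$ pass uniformly close to $x_i$. These two disjoint sets are then at $\rho_{x_i}$-distance at least some fixed $\rho_0>0$.

For each orbit of vertices fix a partition of unity in $\A$ whose supports have diameter less than $\rho_0$, and translate it to $x_i$. Let $f_i$ be the sum of the members whose support meets $U_i^+$. Then $f_i=0$ on $U_i^-$, $f_i=1$ on $U_i^+$, and the energy of $f_i$ is uniformly bounded. Moreover $df_i(e_j)=\delta_{ij}$, and the supports of the $df_i$ have bounded overlap. So the cocycle $\omega=\sum a_idf_i$ satisfies $\|\omega\|^2\le C\sum a_i^2$. Since $\langle\sum a_jb(e_j),\omega\rangle=\sum a_j^2$, the lower bound follows.
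\end{proof}

We will use the following theorem of Bordenave and Collins.

\begin{theo}[\cite{BC24}]\label{theo-strong}
Let $F'$ be a finitely generated free group. Define $\sigma_n\colon F'\to O(n)$ by sending a basis to independent Haar distributed matrices. For every matrix $M$ over $\R F'$ and every $\eta>0$, with probability tending to $1$,
$$\|\sigma_n(M)\|\le\|\lambda(M)\|+\eta\quad\text{and}\quad\|(\Lambda^2\sigma_n)(M)\|\le\|\lambda(M)\|+\eta,$$
where $\lambda$ is the regular representation of $F'$.
\end{theo}

By asymptotic freeness and invariance under conjugation, each fixed matrix entry of $\sigma_n(f)$ also tends to $0$ in probability when $f\ne1$.

\begin{proof}[Proof of Theorem \ref{thm-special}]
We divide the proof into five steps.
\medskip

\noindent\textbf{Step 1:} \emph{a family of flat connections in infinite dimension.}
Take $\Delta=\Gamma$ and $\Hi=\ell^2(E)$. This is a multiple of $\ell^2(\Gamma)$, and $\ell^2(\Gamma)$ embeds in $\ell^2(F)\otimes\ell^2(\Gamma)$. So Proposition \ref{prop-gap} applies to $\Hi$ and to $\g(\Hi)\subseteq\Hi\oplus(\Hi\otimes\Hi)$.

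Let $B(e)$ be the boost associated with $b(e)$. Since $\delta B=0$, we have $\curv(\eps B)=\eps^2\alpha+O(\eps^3)$ for some $\alpha$. Choose $B_2$ with $\delta B_2=-\alpha$. Then $\curv(\eps B+\eps^2B_2)=O(\eps^3)$, and Lemma \ref{lemma-correct} gives flat connections
$$A_\eps=\eps B+\eps^2B_2+O(\eps^3).$$

\noindent\textbf{Step 2:} \emph{for every $K>0$ and all small enough $\eps$, every geodesic $\gamma$ of length $k\le K/\eps^2$ satisfies}
\begin{equation}\label{eq-growth}
\tfrac18c_0\eps^2k-1\le D_{A_\eps}(\gamma)\le2\eps^2k+2.
\end{equation}
Let $\gamma=e_1\cdots e_k$. Put $u_j=(t_j,\xi_j)=\hol(e_1\cdots e_j)^{-1}p$ and $m_k=\max_{j\le k}t_j$. Then $t_k=\cosh D_{A_\eps}(\gamma)$, $t_j^2=1+|\xi_j|^2$ and $u_j=\exp(-A_\eps(e_j))u_{j-1}$. We have
$$\exp(-A_\eps(e))=1-\eps B(e)+\eps^2W(e)+O(\eps^3),$$
where $W(e)=\frac12B(e)^2-B_2(e)$ is compact and depends equivariantly on $e$. Summing the $\Hi$-components,
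$$\xi_k=-\eps\sum_{j=1}^kt_{j-1}b(e_j)+\eps^2\sum_{j=1}^k\operatorname{pr}_\Hi W(e_j)u_{j-1}+O(\eps^3km_k).$$
Given $\eta>0$ there is $r$ such that $\operatorname{pr}_\Hi W(e)$ is $\eta$-close to an operator whose values are supported on the edges within distance $r$ of $e$. Along a geodesic these supports have bounded overlap. Hence the middle term has norm $O\big(\eps^2(\eta k+C_r\sqrt k)m_k\big)$. Since $k\le K/\eps^2$ and $\eta$ is arbitrary,
$$\Big|\xi_k+\eps\sum_{j=1}^kt_{j-1}b(e_j)\Big|=o(1)\,m_k\qquad\text{as }\eps\to0,$$
uniformly in $\gamma$.

The upper bound of Lemma \ref{lemma-riesz} now gives $m_k^2\le2+4\eps^2\sum_{j<k}m_j^2$, hence $m_k^2\le2e^{4\eps^2k}\le2e^{4K}$. In particular the error above tends to $0$ uniformly. The lower bound of the same lemma then gives $t_k^2\ge\frac12+\frac12c_0\eps^2\sum_{j<k}t_j^2$, hence $t_k^2\ge\frac12e^{c_0\eps^2k/4}$. These two estimates imply \eqref{eq-growth}.
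\medskip

We now fix the constants. By the local-to-global principle \cite[Chapitre 3]{CDP90}, there is $K$ such that every $K$-local $(8/c_0,10)$-quasigeodesic in a real hyperbolic space is a quasigeodesic with uniform constants. This $K$ does not depend on the dimension. Fix $\eps$ so that \eqref{eq-growth} holds and $\|A_\eps\|_\infty<\eps_0$, and put $R=K/\eps^2$.

Call a connection $A$, for any $\Delta$ and $\Hi$, \emph{controlled} if $\|A\|_\infty<\eps_0$ and
$$\tfrac18c_0\eps^2k-2<D_A(\gamma)<2\eps^2k+3$$
for all geodesics $\gamma$ of length $k\le R$. The finitely many quantities involved are uniformly continuous in $A$, with a modulus of continuity independent of $\Hi$. The connection $A_\eps$ is controlled.
\medskip

\noindent\textbf{Step 3:} \emph{there is a normal subgroup $\Delta\le\Gamma$ of finite index such that, for $N=\Delta\cap N_0$, there is a flat, controlled, $\Gamma$-equivariant connection $A'$ for the representation $\Hi'=\ell^2(N\backslash E)$.}

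Let $A^r(e)$ be the compression of $A_\eps(e)$ to the span of $p$ and of the edges within distance $r$ of $e$. Then $A^r\to A_\eps$ as $r\to\infty$, so $\curv(A^r)\to0$. Given $r$, residual finiteness provides $\Delta$ whose non-trivial elements move all vertices by much more than $r+R$ and than the perimeters of the cells. Pushing the matrices $A^r(e)$ forward along $E\to N\backslash E$ gives a $\Gamma$-equivariant connection for $\Hi'$. Its curvature has the same norm as that of $A^r$, and it has the same values $D(\gamma)$ on paths of length at most $R$.

The representation $\Hi'$ is a multiple of $\ell^2(\Gamma/N)$, which embeds in $\ell^2(F)\otimes\ell^2(\Gamma/\Delta)$. So Proposition \ref{prop-gap} applies to $\g(\Hi')$, with the same constant $\kappa$. For large $r$, Lemma \ref{lemma-correct} corrects this connection to a flat one which is still controlled.
\medskip

\noindent\textbf{Step 4:} \emph{for large $n$ there is a flat, controlled, $\Delta$-equivariant connection for an orthogonal representation of $\Delta$ on $\R^n$.}

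The group $\Delta$ is now fixed. The quotient $F'=\Delta/N$ has finite index in $F$, so it is free of finite rank. Let $\sigma_n$ be as in Theorem \ref{theo-strong}, viewed as a representation of $\Delta$.

The complexes $C^*(\Delta,\ell^2(F'))$ and $C^*(\Gamma,\ell^2(\Gamma/N))$ are isometric. By Proposition \ref{prop-gap} we therefore have $\delta\delta^*\ge\kappa^{-2}$ on $C^2(\Delta,\ell^2(F'))$. Apply Theorem \ref{theo-strong} to the matrix $C-\delta\delta^*$ over $\R F'$, with $C$ large. With probability tending to $1$, we get $\delta\delta^*\ge(2\kappa)^{-2}$ on $C^2(\Delta,\g(\R^n))$. So the hypothesis of Lemma \ref{lemma-correct} holds.

As a representation of $\Delta$ we have $\Hi'=\ell^2(F')^m$ for some $m$. Send the $m$ standard generators to the first $m$ basis vectors of $\R^n$. This extends to an equivariant linear map $\iota_n\colon(\R F')^m\to\R^n$. On each fixed finite dimensional subspace, $\iota_n$ is arbitrarily close to an isometric embedding, with probability tending to $1$.

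Approximate $A'$ by an equivariant connection $A''$ whose values are finitely supported matrices, as in Step 3. Extend $\iota_n$ by the identity on $\R p$, and put $A_n(e)=\iota_nA''(e)\iota_n^*$, where $\iota_n$ is restricted to the coordinates involved in $A''(e)$. This is a connection for $\sigma_n$. There are finitely many $\Delta$-orbits of cells and of paths of length at most $R$. Hence $\|A_n\|_\infty$, $\|\curv(A_n)\|$ and the numbers $D_{A_n}(\gamma)$ converge in probability to the corresponding quantities for $A''$.

Choose first $A''$ close enough to $A'$, and then $n$ large. With positive probability, Lemma \ref{lemma-correct} then turns $A_n$ into a flat connection which is still controlled.
\medskip

\noindent\textbf{Step 5:} \emph{conclusion.}
Let $\theta$ and $\Phi\colon X^{(0)}\to\HH^n$ be associated with the connection of Step 4, and extend $\Phi$ geodesically over edges. Parametrize a geodesic of $X$ by $\eps^2$ times arc length. Its image under $\Phi$ is a $K$-local $(8/c_0,10)$-quasigeodesic, hence a uniform quasigeodesic. So $\Phi$ is an equivariant quasi-isometric embedding. Since $\Delta$ is torsion-free, $\theta$ is faithful, discrete and convex cocompact.
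\end{proof}

\section{Torsion-free groups}\label{sec-tf}
It remains to check the other hypothesis of Theorem \ref{thm-special}.

\begin{prop}\label{prop-special}
The group $G$ is virtually special.
\end{prop}

Call a finitely generated subgroup of $G$ \emph{bad} if it is not virtually special. By Proposition \ref{prop-qc} and Theorem \ref{theo-cited}(i), a finitely generated subgroup which contains a bad one is bad. Subgroups of finite index of a bad group are bad. By Theorem \ref{theo-cited}(ii) and (iv), and induction on $k$, the kernel of any homomorphism from a bad group to $\Z^k$ contains a bad subgroup.

We will find a cocycle which is non-trivial on every bad subgroup. We will then show that it takes values in series with such small supports that it must be trivial on some bad subgroup.

\subsection{Cocycles with small support}

\begin{lemma}\label{lemma-induced}
Let $B$ be bad. Let $V=\bigoplus_zV_z$ be a $B$-module whose summands are permuted by $B$, with stabilizers $B_z$ which are finitely generated and not bad. Then every cocycle $c\colon B\to V$ is a coboundary on some bad subgroup.
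\end{lemma}
\begin{proof}
Let $c_z\colon B\to V_z$ be the components of $c$. Those which are non-zero form finitely many orbits, and we discard the others. In a Cayley graph of $B$, the edges along which $c_z$ changes form finitely many $B_z$-orbits, and along each edge only finitely many $c_z$ change. Choose equivariantly connected, $B_z$-cocompact subgraphs $N_z$ containing these edges. Add to $N_z$ the complementary components which stay at bounded distance from it. Some component remains, because $B_z$ has infinite index. Each vertex lies in finitely many $N_z$, and $c_z$ is constant on each complementary component.

Whenever $N_z$ has at least two complementary components, each component $U$ defines a wall $\{U,B\setminus U\}$ with two deep sides. Both sides are connected and $B$ is finitely presented, so the set of edges joining them is coarsely connected. The stabilizer of the wall acts cocompactly on this set. It is therefore finitely generated, hence quasiconvex. There are finitely many orbits of walls, so $B$ acts cocompactly on the dual cube complex \cite{Sag97}. By Theorem \ref{theo-cited}(ii), some vertex has a bad stabilizer $B'$.

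This vertex is a consistent choice of a side for each wall. It chooses the side containing $1$ for all but finitely many walls. For each $z$ it therefore selects at most one component $U_z$; if there is only one component, we call it $U_z$. For all but finitely many $z$, the component $U_z$ exists and contains $1$. The finite set of indices for which it does not exist is $B'$-invariant. It must be empty, since otherwise a subgroup of finite index of $B'$ would lie in some $B_z$.

So $\xi=\sum_zc_z(U_z)$ is a well defined element of $V$. For $g\in B'$ we have $U_{gz}=gU_z$ and $c_{gz}(gx)=c_{gz}(g)+gc_z(x)$. Hence $\xi=c(g)+g\xi$.
\end{proof}

Let $A$ be a subgroup of $G$ and let $\Omega=Au$. Let $\F$ be a family of finitely generated subgroups of $A$, invariant under conjugation by $A$ and contained in finitely many conjugacy classes of $G$. A subset of $\Omega$ is \emph{$\F$-small} if it is covered by finitely many \emph{products} $H_1\cdots H_lv$, with $l\ge0$, $H_i\in\F$ and $v\in\Omega$.

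\begin{lemma}\label{lemma-small}
Let $V$ be an $A$-invariant space of functions on $\Omega$ with $\F$-small supports, closed under multiplication by indicator functions. Let $B\le A$ be bad, and suppose that no member of $\F$ contains a bad subgroup of $B$. Then every cocycle $B\to V$ is a coboundary on some bad subgroup.
\end{lemma}
\begin{proof}
Let $V_l\subseteq V$ consist of the functions whose support is covered by finitely many products with at most $l$ factors. The cocycle takes values in some $V_l$. We will give a finite filtration of $V_l$ whose quotients satisfy the assumptions of Lemma \ref{lemma-induced}. Applying that lemma to each quotient in turn finishes the proof. The module $V_0$ is a free permutation module, so it is enough to filter $V_l/V_{l-1}$ for $l\ge1$.

For $\xi\in V_l$, let $\Sigma(\xi)$ be the set of points of $G\cup\partial G$ which have no neighbourhood $U$ with $1_U\xi\in V_{l-1}$. This set is closed and depends equivariantly on $\xi$. By compactness it is empty exactly when $\xi\in V_{l-1}$.

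We claim that if $\xi$ is supported in $H_1\cdots H_lv$ then $\Sigma(\xi)\subseteq\Lambda(H_1)$. Let $\zeta\in\partial G\setminus\Lambda(H_1)$, and choose a point $w$ far from $H_1$ on a ray from $1$ to $\zeta$. If $x=h_1\cdots h_lv$ is close to $\zeta$, then the geodesic $[1,x]$ passes near $w$. By quasiconvexity and thin polygons, this geodesic stays within a bounded distance of $\bigcup_ih_1\cdots h_{i-1}H_i$. So for some $i\ge2$ there is $g\in h_1\cdots h_{i-1}H_i$ within a bounded distance of $w$. Then $x\in gH_i\cdots H_lv$, with $g$ in a fixed finite subset of $A$. Moving $g$ to the right shows that this set is a product with fewer than $l$ factors. The claim follows.

Let $\mathcal Z$ be the family of the non-empty intersections of sets $\Lambda(H)$, $H\in\F$. The \emph{depth} of $Z\in\mathcal Z$ is the number of distinct sets $\Lambda(H)$, $H\in\F$, which contain it. By finite height the depth is bounded. If two distinct members of $\mathcal Z$ have the same depth, their intersection is empty or deeper. The stabilizer of $Z$ is quasiconvex and has a subgroup of finite index inside a member of $\F$. So its intersection with $B$ is finitely generated and not bad.

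Let $V_{l,d}$ consist of the $\xi\in V_l$ for which $\Sigma(\xi)$ is covered by finitely many sets of depth at least $d$. Then $V_{l,1}=V_l$, and $V_{l,d}=V_{l-1}$ for large $d$. For $Z$ of depth $d$, let $V_Z\subseteq V_{l,d}/V_{l,d+1}$ consist of the classes of those $\xi$ for which $\Sigma(\xi)$ is covered by $Z$ and finitely many deeper sets. The sum of the $V_Z$ is direct, because distinct sets $Z$ meet in deeper ones.

To see that the $V_Z$ span, suppose that $\Sigma(\xi)$ is covered by $Z_1,\dots,Z_k$, of depth $d$, and by deeper sets. Partition $G$ into sets $U_i$ so that $Z_i$ is $\rho$-closest, among $Z_1,\dots,Z_k$, to each point of $U_i$. Then $\bar U_i\cap Z_j\subseteq Z_i$ for all $j$. Since $\Sigma(1_{U_i}\xi)\subseteq\Sigma(\xi)\cap\bar U_i$, the class of $1_{U_i}\xi$ lies in $V_{Z_i}$.
\end{proof}

\subsection{Rational series}
By Proposition \ref{prop-b2} the group $G$ is locally indicable. We recall three known consequences.
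\begin{itemize}
\item[(a)] The division closure $\D$ of $\C G$ in the algebra $\mathcal U(G)$ of affiliated operators is a division ring \cite{JL20}. Write $\D_H$ for the division closure of $\C H$. If $H/H'\cong\Z^k$, then $\D_H$ is the Ore field of fractions of the crossed product $\D_{H'}*\Z^k$, see \cite[Chapter 10]{Luc02}. In particular, given $\varphi\colon H\to\Z$, each $x\in\D_H$ has a Laurent expansion $x=\sum_{j\ge j_0}x^{(j)}$, with $x^{(j)}$ homogeneous of degree $j$. For $x\ne0$ we write $x_\varphi$ for the lowest non-zero component.
\item[(b)] $G$ has a left-invariant order such that, for every pair $C<C'$ of consecutive convex subgroups, $C$ is normal in $C'$ and $C'/C$ embeds in $\mathbb Q$ as an ordered group \cite[Section 2]{Gra20}. We fix such an order.
\item[(c)] Let $\N$ be the space of the functions $G\to\C$ with well-ordered support. The left action of $\C G$ on $\N$ extends to $\D$, by \cite[Theorem 8.1 and Corollary 8.3]{Gra20}.
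\end{itemize}
The operators on $\N$ which commute with a given one form a division closed ring. Hence \emph{the elements of $\D_H$ commute with restriction to any left $H$-invariant subset of $G$}.

Let $C$ be a convex subgroup and let $\F$ be a finite family of finitely generated subgroups of $G$. For $u\in G$, let $\F_{uC}$ be the family of those conjugates of members of $\F$ which are contained in $uCu^{-1}$. Let $\Sm(C,\F)$ be the set of the $\xi\in\N$ whose support meets every coset $uC$ in an $\F_{uC}$-small set. It is a $\C G$-submodule, closed under restriction to subsets. Call $x\in\D$ \emph{tame} if there is a finite family $\F_0$ such that $x$ preserves $\Sm(C,\F)$ for every $C$ and every $\F\supseteq\F_0$. The tame elements form a ring containing $\C G$.

\begin{lemma}\label{lemma-tame}
Every element of $\D$ is tame.
\end{lemma}
\begin{proof}
\textbf{Step 1:} \emph{a complexity.}
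An \emph{expression} is either a complex number or has one of the forms $\mathsf e+g\mathsf e'$, $\mathsf e\mathsf e'$, $\mathsf e^{-1}$. Here $\mathsf e,\mathsf e'$ are expressions, $g\in G$, and we invert only expressions with non-zero value in $\D$. The elements $g$ which occur are the \emph{letters}. By conjugating letters we can move group elements to the left, so every element of $\D$ is $g$ times the value of an expression.

Let $\oplus$ and $\otimes$ be the natural sum and product of ordinals. They are commutative, distributive and strictly increasing on non-zero ordinals. Give weight $1$ to complex numbers, and put
$$|\mathsf e+g\mathsf e'|=|\mathsf e|\oplus|\mathsf e'|,\qquad|\mathsf e\mathsf e'|=|\mathsf e|\otimes|\mathsf e'|,\qquad|\mathsf e^{-1}|=\omega^{\omega^{|\mathsf e|}}.$$
For $x\ne0$ let $\|x\|$ be the least weight of an expression whose value lies in $Gx$, and put $\|0\|=0$. Then $\|x+y\|\le\|x\|\oplus\|y\|$, $\|xy\|\le\|x\|\otimes\|y\|$ and $\|x^{-1}\|\le\omega^{\omega^{\|x\|}}$.

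Let $\mathsf e$ have value $x$ and letters in $H$, and let $\varphi\colon H\to\Z$. We claim that:
\begin{itemize}
\item[(1)] $\bigoplus_{j\in J}\|x^{(j)}\|\le|\mathsf e|$ for every finite set $J$;
\item[(2)] if $\varphi$ is non-zero on some letter, then $\|x^{(j)}\|<|\mathsf e|$ for all $j$.
\end{itemize}
If $\varphi$ vanishes on all letters then $x=x^{(0)}$ and there is nothing to prove. Otherwise we use induction on the length of the expression. Let $y,y'$ be the values of $\mathsf f,\mathsf f'$.

For $\mathsf e=\mathsf f+g\mathsf f'$, claim (1) is immediate. Claim (2) follows from (2) for $\mathsf f$ or $\mathsf f'$, unless $g$ is the only letter with $\varphi(g)\neq0$. In that case each $x^{(j)}$ comes from only one of the two summands.

For $\mathsf e=\mathsf f\mathsf f'$ we have the finite sums $x^{(j)}=\sum_iy^{(i)}y'^{(j-i)}$, and (1) follows by distributivity. If $\varphi$ is non-zero on a letter of $\mathsf f$, then $\|x^{(j)}\|\le(\max_i\|y^{(i)}\|)\otimes|\mathsf f'|<|\mathsf e|$, where $i$ ranges over the terms of the sum. The other case is symmetric.

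For $\mathsf e=\mathsf f^{-1}$, each $x^{(j)}$ is a polynomial in the components of $y$ and in $y_\varphi^{-1}$. By (2) for $\mathsf f$, these all have complexity less than $|\mathsf e|$. The ordinals less than $|\mathsf e|=\omega^{\omega^{|\mathsf f|}}$ are closed under $\oplus$ and $\otimes$, so (1) and (2) follow.
\medskip

\noindent\textbf{Step 2:} \emph{the induction.}
We show that the value of every expression is tame, by induction on weight and then on length. Only the case $\mathsf f^{-1}$ needs an argument. Let $y$ be the value of $\mathsf f$, which is tame, and let $H$ be the group generated by its letters. For every non-zero $\varphi\colon H\to\Z$, claim (2) gives $\|y_\varphi^{-1}\|<|\mathsf f^{-1}|$. So $y_\varphi^{-1}$ is tame.

Let $H/H'$ be the largest free abelian quotient of $H$, and write $y=r^{-1}s$ with $r,s\in\D_{H'}*(H/H')$. Then $y_\varphi=r_\varphi^{-1}s_\varphi$, and $r_\varphi,s_\varphi$ are sums of some of the finitely many terms of $r,s$. So there are only finitely many elements $y_\varphi$. Let $\F_0$ consist of $H$ and of the families which witness the tameness of $y$ and of the $y_\varphi^{-1}$.

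Let $\F\supseteq\F_0$, $\xi\in\Sm=\Sm(C,\F)$ and $\eta=y^{-1}\xi$. We must show that $\eta$ has small support in a given coset $uC$. We can restrict $\xi$ and $\eta$ to the $H$-invariant set $HuC$. If $H\le uCu^{-1}$ then $H\in\F_{uC}$, and we are done because $\operatorname{supp}\eta\subseteq H\operatorname{supp}\xi$.

Otherwise let $C_1<C_2$ be the consecutive convex subgroups such that $u^{-1}Hu$ lies in $C_2$ but not in $C_1$. Then $C\le C_1$. Projecting $u^{-1}Hu$ to $C_2/C_1$ gives a surjection $\varphi\colon H\to\Z$. Define the \emph{level} of a point of $huC$ to be $\varphi(h)$. With the right choice of sign it is a non-decreasing function on $HuC$. So every series supported in $HuC$ has levels bounded below.

Let $\zeta\ne0$ be such a series, with lowest part $\zeta_0$. The ring $\D_{H'}$ preserves levels, so the lowest parts of $r\zeta$ and $s\zeta$ are $r_\varphi\zeta_0$ and $s_\varphi\zeta_0$. From $r(y\zeta)=s\zeta$ it follows that the lowest part of $y\zeta$ is $y_\varphi\zeta_0$.

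Let $\eta_j$ be the part of $\eta$ of level $j$, and assume that the finite sum $\eta_{<j}=\sum_{i<j}\eta_i$ lies in $\Sm$. If $\eta_j\ne0$, then $y_\varphi\eta_j$ is the lowest part of $y(\eta-\eta_{<j})=\xi-y\eta_{<j}$, which lies in $\Sm$. Hence $\eta_j\in y_\varphi^{-1}\Sm\subseteq\Sm$. By induction every $\eta_j$ lies in $\Sm$. The coset $uC$ is contained in one level, so the proof is complete.
\end{proof}

\subsection{The proof of Theorem \ref{thm-main}}

\begin{proof}[Proof of Proposition \ref{prop-special}]
Let $I_G$ be the augmentation ideal, and consider the cocycle $c(g)=1\otimes(g-1)$ with values in $\D\otimes_{\C G}I_G\cong\D^m$. We first show that $c$ is not a coboundary on any bad subgroup $B$.

Such a group is non-elementary. Choose $f\in\A$, on a Cayley graph of $G$, which is not constant on $\Lambda(B)$. The formula $c_f(g)(x)=f(x^{-1}g)-f(x^{-1})$ defines a cocycle with values in $\ell^2(G)\subseteq\mathcal U(G)$. It is the image of $c$ under a $\D$-linear map. Suppose it is a coboundary on $B$ in $\mathcal U(G)$. Multiplying on the right by suitable projections, we see that it is a limit of $\ell^2$-coboundaries. Since $B$ is not amenable, it is then an $\ell^2$-coboundary: $c_f(g)=g\eta-\eta$ for $g\in B$. Evaluating at $1$ shows that $f(g)\to f(1)-\eta(1)$ as $g\to\infty$ in $B$, a contradiction.

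Applying $\D$ to the series $1\in\N$ identifies $\D^m$ with a direct summand of $\N^m$. So $c$, viewed in $\N^m$, is still not a coboundary on any bad subgroup. By Lemma \ref{lemma-tame}, applied to the coordinates of $c$ on a generating set, there is a finite family $\F$ such that $c$ takes values in $\Sm(C,\F)^m$ for every convex subgroup $C$.

Suppose that $G$ is bad. By finite height we can choose a bad subgroup $B$ contained in as many conjugates of members of $\F$ as possible. Any such conjugate which contains a bad subgroup of $B$ then contains $B$. Choose a bad subgroup $B_1\le B$ on which all homomorphisms $B\to\Z$ vanish.

For $w\in G$, let $C_w<C_w'$ be the consecutive convex subgroups such that $w^{-1}Bw$ lies in $C'_w$ but not in $C_w$. The group $wC_ww^{-1}$ contains $B_1$ but not $B$. Hence no member of $\F_{wC_w}$ contains a bad subgroup of $B$. Restricting series to $wC_w$ turns $c$ into a cocycle $c_w$ of $B_1$. By Lemma \ref{lemma-small}, any finite set of the cocycles $c_w$ become coboundaries on a common bad subgroup of $B_1$.

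Finitely many of them are enough. Indeed $c$ and the $c_w$ define $\D_{B_1}$-linear maps on the finite dimensional space $M=\D_{B_1}\otimes_{\C B_1}I_{B_1}$. The cosets $wC_w$ cover $G$, so $\ker c$ is the intersection of the spaces $\ker c_w$, and therefore of finitely many of them. Let $B_2\le B_1$ be a bad subgroup on which these finitely many $c_w$ are coboundaries.

Let $M_2\subseteq M$ be spanned by the elements $1\otimes(g-1)$, $g\in B_2$. Let $M_2'$ be the kernel of the multiplication map $M_2\to\D_{B_1}$. A cocycle with values in a $\D_{B_1}$-module is a coboundary on $B_2$ exactly when the associated linear map vanishes on $M_2'$. So $M_2'\subseteq\ker c$, and $c$ is a coboundary on the bad group $B_2$. This contradiction shows that $G$ is not bad.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
A virtually Kleinian group is virtually torsion-free by Selberg's lemma. Conversely, a torsion-free subgroup of finite index has the same boundary. It is virtually special by Proposition \ref{prop-special}, hence virtually Kleinian by Theorem \ref{thm-special}.
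\end{proof}

\end{document}
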